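\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\usepackage{thmtools}
\usepackage{thm-restate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem*{definition}{Definition}
\newtheorem*{remarks}{Remarks}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\tr}{tr}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title[Diameters of Schreier graphs with few generators]{Diameters of Schreier graphs with few generators and orbits of $\Aut(F_k)$}
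\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $k$ random elements of an arbitrary permutation group of degree $n$ define a Schreier graph whose components have diameter at most $k^{O(1)}n^{O(k^{-1/4})}$ with high probability. Thus for each $\varepsilon>0$ a bounded number of random generators gives diameter $O(n^{\varepsilon})$, whereas theorems of Alon--Roichman type require about $\log n$ generators. The estimate holds separately in every Nielsen class. In particular, every subgroup of index $n$ in the free group $F_k$ has coset representatives of this length with respect to some free basis. The proof rests on Property (T) for $\Aut(F_k)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a set with $n$ elements, and let
\[ x=(x_1,\dots,x_k)\in\Sym(X)^k \]
be a tuple of permutations, where $k\ge2$. The \emph{Schreier graph} of $x$ has vertex set $X$ and an unoriented edge from $p$ to $x_ip$ for every $p$ and $i$. We write $d_x$ for its path metric, and $\diam(x)$ for the largest diameter of a connected component. Cayley graphs correspond to the action of a group on itself. The subject of this paper is the size of $\diam(x)$ when the $x_i$ are drawn at random from a group $G\le\Sym(X)$ about which nothing is assumed.

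With many generators this is well understood. Alon and Roichman \cite{AR94} proved that $O(\log|G|)$ random elements of any finite group give an expanding Cayley graph. Sabatini \cite{Sa21} proved the same for the Schreier graph of $O(\log n)$ random elements of a transitive group. Dona and Sabatini \cite{DS24} obtained the optimal bound $O(\log_kn)$ on the diameter when $k\ge(\log n)^{1+\varepsilon}$.

These theorems leave open the range below $\log n$, and especially the case of bounded $k$. There the known estimates concern particular families, such as cyclic groups \cite{AG10,MS13} and symmetric groups \cite{FJRST98,HSZ15}. Breuillard and Tointon \cite{BT16} describe the Cayley graphs of diameter at least $|G|^\varepsilon$ in terms of virtually nilpotent quotients. Such a description is not available for Schreier graphs, since every regular graph of even degree is one.

For bounded $k$ the diameter can be a power of $n$: each generating $k$-tuple of $(\Z/m)^k$ gives a Cayley graph of diameter $k\lfloor m/2\rfloor$, which has order $n^{1/k}$. The problem is therefore whether an upper bound $n^{\varepsilon(k)}$, with $\varepsilon(k)\to0$, holds for all groups and all actions. We will show that it does, and that much less randomness is needed than independent sampling provides.

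A \emph{Nielsen move} replaces one entry $x_i$ of a tuple by one of
\begin{equation}\label{eq:moves}
x_ix_j,\qquad x_ix_j^{-1},\qquad x_jx_i,\qquad x_j^{-1}x_i\qquad(j\ne i),
\end{equation}
and leaves the other entries unchanged. A \emph{Nielsen class} is an orbit of the group generated by these moves. We call a random tuple \emph{Nielsen invariant} if every move preserves its law. Examples are a uniform element of $G^k$, a uniform generating $k$-tuple of $G$, and a uniform element of any one Nielsen class. Our main result is the following.

\begin{restatable*}{theorem}{mainthm}\label{thm:main}
There are absolute constants $c,C>0$ with the following property. Let $k\ge2$, put $r=ck^{1/4}$, and let $x$ be a Nielsen invariant random $k$-tuple of permutations of a set with $n$ elements. Then
\[ \bigl(\E\,\diam(x)^r\bigr)^{1/r}\le Ck^4\,n^{3/r}\log(2n). \]
\end{restatable*}

The letters $c$, $C$ and $r$ keep this meaning throughout. The logarithm can be absorbed in the other factors, as $\log n\le rn^{1/r}$. For independent generators we obtain a substitute for the Alon--Roichman theorem that applies to every value of $k$.

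\begin{restatable*}{corollary}{corrandom}\label{cor:random}
Let a finite group $G$ act on a set with $n$ elements, and let $x$ be uniformly distributed in $G^k$. With probability at least $1-1/n$,
\[ \diam(x)\le Ck^4\,n^{4/r}\log(2n). \]
If $G$ can be generated by $k$ elements, the same holds for a uniformly distributed generating $k$-tuple. If moreover $G\neq1$, then with probability at least $1-1/|G|$ the simple random walk on the Cayley graph of this generating tuple has spectral gap at least
\[ \bigl(2C^2k^9\,|G|^{8/r}\log^2(2|G|)\bigr)^{-1}. \]
\end{restatable*}

No assumption relates $k$ to the minimal number of generators of $G$, and no proper subtuple of $x$ is required to act transitively. Because Theorem~\ref{thm:main} applies to each Nielsen class, it also has a deterministic consequence, which can be read as a basis reduction theorem for subgroups of free groups.

\begin{restatable*}{corollary}{corbasis}\label{cor:basis}
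Let $U$ be a subgroup of index $n$ in the free group $F_k$, where $k\geq2$, and put $L=Ck^4n^{3/r}\log(2n)$. There is a free basis of $F_k$ with respect to which every coset of $U$ contains a word of length at most $L$, and $U$ is generated by words of length at most $2L+1$.
\end{restatable*}

We do not determine the best exponent. Our upper bound for it has order $k^{-1/4}$, while the abelian example gives the lower bound $1/k$.

The one deep ingredient is the theorem of Kaluba, Kielak and Nowak \cite{KKN21} that $\Aut(F_k)$ has Property (T), together with their estimate for its Kazhdan constant. Lubotzky and Pak \cite{LP01} observed that Property (T) makes the Nielsen classes into expanders, and Lipschitz functions on expanders are concentrated \cite{GM83,AS94}. A move changes $d_x(p,q)$ by at most a factor of $2$, so this principle applies to $\log d_x(p,q)$. Used in that form, however, it does not give tails that improve with $k$. To obtain such tails we replace word length by a comparable quantity that few moves can increase appreciably. The outcome is as follows.

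\begin{restatable*}{theorem}{concthm}\label{thm:conc}
There is an absolute constant $C_1$ with the following property. Suppose that $r\ge2$, let $x$ be uniformly distributed in a Nielsen class in $\Sym(X)^k$, and let $p\ne q$ lie in one orbit of $\langle x_1,\dots,x_k\rangle$. Then
\[ \bigl(\E\,d_x(p,q)^{r}\bigr)^{1/r}\,\bigl(\E\,d_x(p,q)^{-r}\bigr)^{1/r}\le C_1k^2 . \]
\end{restatable*}

Consequently, two points that are adjacent with probability about $1/n$ are typically at distance $O(k^2n^{1/r})$. Theorem~\ref{thm:main} follows once we know that such pairs of points form an expander.

In Section~\ref{sec:prelim} we record the two spectral estimates that will be needed. Section~\ref{sec:conc} contains the proof of Theorem~\ref{thm:conc}. Theorem~\ref{thm:main} and its corollaries are proved in Section~\ref{sec:diam}, which closes with two questions and an application to profinite groups.

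\section{Preliminaries}\label{sec:prelim}

Fix a basis $a_1,\dots,a_k$ of $F_k$. We identify a tuple $x$ with the homomorphism $F_k\to\Sym(X)$ sending $a_i$ to $x_i$, and write $w(x)$ for the image of a word $w$. The moves \eqref{eq:moves} are given by precomposition with the elements of a symmetric set $S\subset\Aut(F_k)$ of $4k(k-1)$ transvections. These generate the special automorphism group $\SAut(F_k)$, which has index two in $\Aut(F_k)$. We write $xg$ for the result of applying $g$ to $x$.

In this section and the next, $\Omega$ is a Nielsen class, and $\E$, $\Prob$ and $\Var$ refer to its uniform probability measure. We put $\|f\|_t=(\E|f|^t)^{1/t}$. The group $H=\langle x_1,\dots,x_k\rangle$ is the same for all $x\in\Omega$, and hence so are the vertex sets of the components of the Schreier graph.

\subsection{Property (T) and variance}

We use the following result, whose proof is computer assisted.

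\begin{theorem}[Kaluba--Kielak--Nowak \cite{KKN21}]\label{thm:KKN}
There is an absolute constant $0<\kappa\le1$ such that the following holds for all $k\ge6$. If $\sigma$ is a unitary representation of $\SAut(F_k)$ without nonzero invariant vectors, then every vector $\xi$ satisfies
\[ \max_{g\in S}\|\sigma(g)\xi-\xi\|\ge\frac{\kappa}{\sqrt k}\,\|\xi\| . \]
\end{theorem}

A symmetrization argument, as in \cite{PZ02}, replaces the maximum by an average. Write $u_+=\max(u,0)$.

\begin{lemma}\label{lem:poincare}
If $k\ge6$, every function $f\colon\Omega\to\R$ satisfies
\[ \Var f\le\frac1{\kappa^2k}\;\E\sum_{g\in S}\bigl(f(x)-f(xg)\bigr)_+^2 . \]
\end{lemma}

\begin{proof}
Let $\sigma$ be the representation of $\SAut(F_k)$ on the functions of mean zero on $\Omega$. It has no nonzero invariant vector, since $\Omega$ is a single orbit. Let $\Theta\le\Aut(F_k)$ be the finite group that permutes and inverts the basis elements. It acts transitively on $S$ by conjugation.

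Apply Theorem~\ref{thm:KKN} to the representation $g\mapsto\bigoplus_{\theta\in\Theta}\sigma(\theta g\theta^{-1})$ and to the vector all of whose components equal $f-\E f$. All elements of $S$ displace this vector by the same amount, and we get
\[ \frac1{|S|}\sum_{g\in S}\E\bigl(f(x)-f(xg)\bigr)^2\ge\frac{\kappa^2}{k}\Var f . \]
The involution $(x,g)\mapsto(xg,g^{-1})$ of $\Omega\times S$ changes the sign of $f(x)-f(xg)$. So the sum is twice the corresponding sum of squared positive parts. Finally, $|S|/2=2k(k-1)\ge k^2$.
\end{proof}

\subsection{The law of a single generator}

The second estimate is elementary. It says that the average of the Schreier graphs over a Nielsen class is an expander.

\begin{lemma}\label{lem:onegen}
Let $k\ge2$, let $O\subset X$ be an orbit of $H$, and put $M(p,q)=\Prob(x_1p=q)$ for $p,q\in O$. Then for all $m\ge1$,
\[ \Bigl|M^m(p,q)-\frac1{|O|}\Bigr|\le2^{-m}. \]
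\end{lemma}

\begin{proof}
Conjugation by $a_j$ is a product of elements of $S$, so $\SAut(F_k)$ contains the inner automorphisms. Hence $\Omega$ is invariant under simultaneous conjugation by $H$, and the law of $x_1$ is invariant under conjugation. Let $\tau$ be a nontrivial irreducible unitary representation of $H$. By Schur's lemma, $\E\,\tau(x_1)$ is a scalar $z$. We claim that $|z|\le1/2$.

Put $H_i(x)=\langle x_j:j\ne i\rangle$, and let $e_i(x)$ be the orthogonal projection onto the vectors fixed by $\tau(H_i(x))$. The groups $H_1(x)$ and $H_2(x)$ generate $H$, so their fixed spaces meet trivially. Thus
\[ \rk e_1(x)+\rk e_2(x)\le\dim\tau . \]
The sequence of moves
\[ (x_1,x_2)\to(x_1x_2,x_2)\to(x_1x_2,x_1^{-1})\to(x_2,x_1^{-1}) \]
exchanges $H_1$ and $H_2$. Therefore $\E\rk e_1\le\frac12\dim\tau$.

Given $x_2,\dots,x_k$, the conditional law of $x_1$ is invariant under right multiplication by $H_1(x)$. Averaging over this subgroup gives $\E\,\tau(x_1)=\E\,\tau(x_1)e_1(x)$. Hence
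\[ |z|\dim\tau=\bigl|\E\tr\bigl(\tau(x_1)e_1(x)\bigr)\bigr|\le\E\rk e_1\le\tfrac12\dim\tau, \]
which proves the claim.

The matrix $M$ acts on $\ell^2(O)$ by $(Mh)(p)=\E\,h(x_1p)$, and it fixes the constants. The functions with sum zero form an orthogonal sum of nontrivial irreducible representations of $H$. By the claim, $M$ has norm at most $1/2$ on this subspace. Now apply $M^m$ to $\delta_q-1/|O|$, which has norm at most $1$, and evaluate at $p$.
\end{proof}

\section{Concentration of distances in a Nielsen class}\label{sec:conc}

We fix the parameters
\begin{equation}\label{eq:parameters}
\eta=\frac{\kappa}{100},\qquad W=\eta\sqrt k,\qquad s=\eta\sqrt W,\qquad r=2s .
\end{equation}
Thus $r=ck^{1/4}$ with $c=2\eta^{3/2}$. Note that $r\ge2$ implies $k\ge6$.

\subsection{A substitute for word length}

For $v\in[0,\infty)^k$ and $i\ne j$, let $v^{ij}$ be the vector obtained from $v$ by replacing $v_j$ with $v_i+v_j$. This is how the letter counts of a word change when it is rewritten after a Nielsen move. The $\ell^1$ norm is too sensitive to this operation when $v$ has few nonzero entries, and the $\ell^\infty$ norm is too sensitive when $v$ has many entries of the same size. We use instead
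\begin{equation}\label{eq:gauge}
\Phi(v)=\min_{\lambda>\|v\|_\infty}\Bigl(\lambda+\frac1W\sum_{i=1}^k\frac{v_i^2}{\lambda-v_i}\Bigr),\qquad v\ne0 .
\end{equation}
The sum is a barrier function, similar to those of \cite{BSS12}. The minimum is attained, because the expression tends to infinity at both ends of the interval $(\|v\|_\infty,\infty)$. The function $\Phi$ is nondecreasing in each coordinate. Taking $\lambda=2\|v\|_\infty$ gives the upper bound in
\begin{equation}\label{eq:comparable}
\|v\|_\infty\le\Phi(v)\le A\|v\|_\infty,\qquad\text{where }A=2+\frac kW\le\frac{3\sqrt k}{\eta}.
\end{equation}

\begin{lemma}\label{lem:gauge}
Every nonzero $v\in[0,\infty)^k$ satisfies
\[ \sum_{i\ne j}\Bigl(1-\Bigl(\frac{\Phi(v)}{\Phi(v^{ij})}\Bigr)^{s}\Bigr)^2\le164\,\eta^2k, \]
where the sum runs over ordered pairs.
\end{lemma}

\begin{proof}
Every summand lies in $[0,1]$, by monotonicity. Let $\lambda$ attain the minimum in \eqref{eq:gauge}, and put $t_i=v_i/(\lambda-v_i)$. Differentiating with respect to $\lambda$ gives
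\[ \sum_i t_i^2=W. \]
For a pair $(i,j)$, write $a=\max(v_i,v_j)$ and $b=\min(v_i,v_j)$. There are two cases.

Suppose first that $b>(\lambda-a)/2$. Since $a\ge b$, this forces $a>\lambda/3$. Therefore
\[ t_it_j=\frac{b}{\lambda-a}\cdot\frac{a}{\lambda-b}>\frac12\cdot\frac13 . \]
As $\sum_{i,j}t_i^2t_j^2=W^2$, there are at most $36W^2$ such pairs. They contribute at most $36W^2$ to the sum.

Suppose now that $b\le(\lambda-a)/2$. Then $\lambda-a-b\ge(\lambda-a)/2>0$, so the same $\lambda$ is admissible for $v^{ij}$. Only the $j$th term of \eqref{eq:gauge} changes, and
\[ \Phi(v^{ij})\le\Phi(v)+\frac1W\cdot\frac{(a+b)^2}{\lambda-a-b}\le\Phi(v)+\frac{8a}{W}\cdot\frac{a}{\lambda-a}. \]
We have $a\le\Phi(v)$ and $a/(\lambda-a)=\max(t_i,t_j)$. Hence $\Phi(v^{ij})\le(1+u)\Phi(v)$ with $u=8\max(t_i,t_j)/W$. Since $1-(1+u)^{-s}\le su$, these pairs contribute at most
\[ \frac{64s^2}{W^2}\sum_{i\ne j}(t_i^2+t_j^2)\le\frac{128s^2k}{W}. \]

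By \eqref{eq:parameters}, the two contributions add up to at most $36\eta^2k+128\eta^2k$.
\end{proof}

\subsection{Moment estimates}

\begin{definition}
A function $\rho\colon\Omega\to(0,\infty)$ is \emph{controlled} if for each $x\in\Omega$ there is a nonzero $v\in[0,\infty)^k$ with the following properties:
\begin{enumerate}
\item $\rho(x)=\Phi(v)$;
\item one can assign to each $g\in S$ an ordered pair $(i,j)$ of distinct indices, using every pair exactly four times, in such a way that $\rho(xg)\le\Phi(v^{ij})$.
\end{enumerate}
\end{definition}

This condition only limits how much $\rho$ can increase. That is enough to bound its negative moments, because Lemma~\ref{lem:poincare} involves only positive parts.

\begin{lemma}\label{lem:moments}
Suppose that $r\ge2$ and that $\rho$ is controlled. Then at least three fifths of the points $x\in\Omega$ satisfy
\[ \|1/\rho\|_r\le3/\rho(x). \]
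\end{lemma}

\begin{proof}
Put $f=\rho^{-s}$. For every $x$, Lemma~\ref{lem:gauge} gives
\[ \sum_{g\in S}\bigl(f(x)-f(xg)\bigr)_+^2=f(x)^2\sum_{g\in S}\Bigl(1-\Bigl(\frac{\rho(x)}{\rho(xg)}\Bigr)^s\Bigr)_+^2\le656\,\eta^2k\,f(x)^2 . \]
Since $656\eta^2\le\kappa^2/11$, Lemma~\ref{lem:poincare} yields $\Var f\le\frac1{11}\E f^2$. Equivalently,
\[ \Var f\le\tfrac1{10}(\E f)^2\qquad\text{and}\qquad\E f^2\le\tfrac{11}{10}(\E f)^2 . \]
By Chebyshev's inequality, $f(x)\ge\frac12\E f$ with probability at least $3/5$. At any such point we have $\|f\|_2\le3f(x)$. As $s\ge1$, it follows that
\[ \|1/\rho\|_{r}=\|f\|_2^{1/s}\le3^{1/s}/\rho(x)\le3/\rho(x). \qedhere \]
\end{proof}

A distance can be described by paths or, dually, by Lipschitz functions. Each description produces a controlled function, and together they bound both tails.

\concthm

\begin{proof}
Write $d(x)=d_x(p,q)$, and let $O$ be the orbit containing $p$ and $q$.

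For a word $w$ in the letters $a_i^{\pm1}$, not necessarily reduced, let $N(w)$ be the vector whose $i$th entry counts the occurrences of $a_i^{\pm1}$. Define
\[ \rho(x)=\min\{\Phi(N(w)):w(x)p=q\}. \]
The words in question are nonempty, and $|w|/k\le\|N(w)\|_\infty\le|w|$. By \eqref{eq:comparable} the minimum exists, and
\begin{equation}\label{eq:primal}
d(x)/k\le\rho(x)\le A\,d(x).
\end{equation}

We check that $\rho$ is controlled. Let $w$ attain the minimum at $x$, and put $v=N(w)$. Suppose that $y=xg$ is obtained by multiplying $x_i$ on one side by $x_j^{\pm1}$. Then $x_i$ is a product of $y_i$ and $y_j^{\mp1}$. Substituting this product into $w$ gives a word $w'$ with $w'(y)=w(x)$ and $N(w')=v^{ij}$. So $\rho(y)\le\Phi(v^{ij})$, as required.

For the dual description, let $\mathcal H$ be the finite set consisting of the functions
\[ z\longmapsto d_y(p,z)/d_y(p,q)\qquad(y\in\Omega) \]
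on $O$. Each $h\in\mathcal H$ satisfies $h(p)=0$ and $h(q)=1$. Let $\ell(x,h)$ be the vector with entries
\[ \ell_i(x,h)=\max_{z\in O}|h(x_iz)-h(z)|, \]
and define
\[ \rho^*(x)=\min_{h\in\mathcal H}\Phi(\ell(x,h)). \]
Following a geodesic from $p$ to $q$, we see that $\|\ell(x,h)\|_\infty\ge1/d(x)$ for all $h\in\mathcal H$. Equality holds for the function corresponding to $y=x$. Thus
\begin{equation}\label{eq:dual}
1/d(x)\le\rho^*(x)\le A/d(x).
\end{equation}

Let $h$ attain the minimum at $x$, and put $v=\ell(x,h)$. If $g$ multiplies $x_i$ on one side by $x_j^{\pm1}$, then $\ell_i(xg,h)\le v_i+v_j$, and the other entries do not change. So $\rho^*(xg)\le\Phi(v^{ji})$ by monotonicity, and $\rho^*$ is controlled as well.

Two subsets of $\Omega$ of measure at least $3/5$ must meet. Hence there is a point $x^0$ at which the conclusion of Lemma~\ref{lem:moments} holds for both $\rho$ and $\rho^*$. From \eqref{eq:primal} and \eqref{eq:dual} we obtain
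\[ \|1/d\|_r\le A\|1/\rho\|_r\le\frac{3A}{\rho(x^0)}\le\frac{3Ak}{d(x^0)} \]
and
\[ \|d\|_r\le A\|1/\rho^*\|_r\le\frac{3A}{\rho^*(x^0)}\le3A\,d(x^0). \]
The product of these bounds is $9A^2k\le81k^2/\eta^2$. So we may take $C_1=81/\eta^2$.
\end{proof}

\section{Schreier graphs of small diameter}\label{sec:diam}

We now combine Theorem~\ref{thm:conc} with Lemma~\ref{lem:onegen}. The link between them is the average of the metrics $d_x$ over a Nielsen class.

\mainthm

\begin{proof}
If $r<2$ then $n^{3/r}\ge n\ge\diam(x)$, and there is nothing to prove. So we assume $r\ge2$. A Nielsen invariant law is a convex combination of uniform measures on Nielsen classes, and $\E\,\diam(x)^r$ is linear in the law. We may therefore assume that $x$ is uniform in a single class $\Omega$.

Put $B=C_1k^2$ and $m=\lceil\log_2(2n)\rceil$. Let $O$ be an orbit of $H$, and define a metric on $O$ by
\[ D(p,q)=\E\,d_x(p,q). \]
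Fix $p\ne q$ in $O$, and write $d=d_x(p,q)$. The inequality of power means gives $\|1/d\|_r^{-1}\le D(p,q)\le\|d\|_r$. Together with Theorem~\ref{thm:conc}, this yields
\begin{equation}\label{eq:twosided}
\|1/d\|_r\le\frac{B}{D(p,q)}\qquad\text{and}\qquad\|d\|_r\le B\,D(p,q).
\end{equation}

Let $M$ be the stochastic matrix of Lemma~\ref{lem:onegen}. If $x_1p=q$ then $d=1$, so the first inequality in \eqref{eq:twosided} gives
\[ M(p,q)\le\E\,d^{-r}\le\bigl(B/D(p,q)\bigr)^r . \]
Thus $M(p,q)D(p,q)\le B\,M(p,q)^{1-1/r}$, and this holds trivially for $p=q$ as well. By H\"older's inequality, every $p\in O$ satisfies
\[ \sum_{q\in O}M(p,q)D(p,q)\le B\sum_{q\in O}M(p,q)^{1-1/r}\le Bn^{1/r}. \]
In other words, each step of the Markov chain $M$ has expected $D$-length at most $Bn^{1/r}$. By the triangle inequality,
\[ \sum_{q\in O}M^m(p,q)D(p,q)\le mBn^{1/r}. \]

Since $2^{-m}\le1/(2|O|)$, Lemma~\ref{lem:onegen} gives $M^m(p,q)\ge1/(2|O|)$. So for each $p$, the average of $D(p,q)$ over $q\in O$ is at most $2mBn^{1/r}$. Averaging the inequality $D(p,p')\le D(p,q)+D(p',q)$ over $q$, we conclude that
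\[ D(p,p')\le4mBn^{1/r}\qquad\text{for all }p,p'\in O . \]

Finally, $\diam(x)^r$ is at most the sum of $d_x(p,q)^r$ over all pairs of distinct points lying in a common orbit. There are at most $n^2$ such pairs. The second inequality in \eqref{eq:twosided} now gives
\[ \E\,\diam(x)^r\le n^2\bigl(4mB^2n^{1/r}\bigr)^r . \]
As $m\le3\log(2n)$, the theorem holds with $C=12C_1^2$.
\end{proof}

The two corollaries follow by choosing the law of $x$.

\corrandom

\begin{proof}
A Nielsen move permutes $G^k$, and it also permutes the set of generating $k$-tuples. In both cases the induced tuple of permutations is therefore Nielsen invariant. By Markov's inequality, $\diam(x)$ exceeds $n^{1/r}$ times the bound in Theorem~\ref{thm:main} with probability at most $1/n$.

For the last assertion, let $G$ act on itself. By \cite[Corollary 1]{DSC93}, a symmetric random walk on a finite group has spectral gap at least $\theta/\gamma^2$ if it gives probability at least $\theta$ to each element of a symmetric generating set whose Cayley graph has diameter $\gamma$. We apply this with $\theta=1/(2k)$.
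\end{proof}

\corbasis

\begin{proof}
Let $X=F_k/U$, and let $\Omega$ be the Nielsen class of the tuple of permutations induced by $a_1,\dots,a_k$. Every tuple in $\Omega$ is induced by a free basis of $F_k$. By Theorem~\ref{thm:main}, one of them has a Schreier graph of diameter at most $L$, and this gives the coset representatives. Choose a spanning tree of this graph that consists of geodesics issuing from the vertex $U$. The edges outside the tree determine loops of length at most $2L+1$, and the words read along these loops generate $U$.
\end{proof}

\begin{remarks}
\begin{enumerate}
\item When $U$ is normal, Corollary~\ref{cor:basis} is a statement about presentations. Every Nielsen class of generating $k$-tuples of a group of order $n$ contains a tuple on which the group has a presentation with all relators of length at most $2L+1$.
\item Suppose that every automorphism of $F_k$ takes $U$ to a conjugate of $U$. Then all free bases give isomorphic Schreier graphs, so the conclusion of Corollary~\ref{cor:basis} holds for every basis. This applies in particular to characteristic subgroups.
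\end{enumerate}
\end{remarks}

Let $\varepsilon(k)$ be the infimum of the numbers $\varepsilon$ such that, for all large $n$, every subgroup of index $n$ in $F_k$ has a Schreier graph of diameter at most $n^\varepsilon$ with respect to some free basis. Corollary~\ref{cor:basis} and the quotients $(\Z/m)^k$ show that
\[ \frac1k\le\varepsilon(k)\le\frac{3}{c\,k^{1/4}} . \]
The fourth root comes from the two cases in Lemma~\ref{lem:gauge}. The first requires $W^2$ to be small compared with $k$, and the second requires $s^2$ to be small compared with $W$.

\begin{question}
Is $\varepsilon(k)=O(1/k)$?
\end{question}

A Schreier graph of small diameter may still have a bottleneck. For this reason our estimate on the spectral gap is confined to Cayley graphs.

\begin{question}
Does every Nielsen class of transitive $k$-tuples on $n$ points contain a tuple whose Schreier graph has spectral gap at least $c_kn^{-\delta(k)}$, where $c_k>0$ and $\delta(k)\to0$ as $k\to\infty$?
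\end{question}

Lastly, we consider infinitely many subgroups at once. A change of basis of $F_k$ alters all distances by a bounded factor, so it cannot improve the exponent along an infinite chain of subgroups. In a profinite group there is enough room to choose a single tuple that works at every level.

\begin{proposition}
Let $G$ be a profinite group that is topologically generated by $k\ge2$ elements. Let $U_1>U_2>\cdots$ be a strictly decreasing chain of open subgroups, and put $n_j=[G:U_j]$. Then $G$ has a topologically generating $k$-tuple whose Schreier graph on $G/U_j$ has diameter at most $Ck^4(2n_j)^{4/r}\log(2n_j)$ for every $j$.
\end{proposition}

\begin{proof}
Fix $J\ge1$ and an open normal subgroup $V$ of $G$ contained in $U_J$. Let $Z(J,V)\subset G^k$ be the set of tuples that generate $G/V$ and satisfy the stated bound for all $j\le J$. This set is closed.

Let $x$ be a uniformly distributed generating $k$-tuple of $G/V$. The stated bound is at least $(4n_j)^{1/r}$ times the bound in Theorem~\ref{thm:main}. By Markov's inequality, it fails at level $j$ with probability at most $1/(4n_j)$. Since $n_j\ge2^{j-1}$, these probabilities add up to at most $1/2$. Hence $Z(J,V)$ is nonempty.

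Any finite intersection of sets of this form contains another one. By compactness they have a common point, and this is the required tuple.
\end{proof}

\end{document}
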